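\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ca}{\mathcal C}
\newcommand{\HdR}{H^1_{\mathrm{dR}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Linear congruences among sums of Ap\'ery-like polynomials]
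{On linear congruences among sums of Ap\'ery-like polynomials and a subgroup theorem for $p$-th powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11A07, 11J81; Secondary 11B65, 11G10, 14L10}

\begin{abstract}
Let $u_k$ be an Ap\'ery-like sequence of elliptic type, such as $\binom{2k}k^2$ or $\sum_j\binom kj^2\binom{k+j}jx^j$. We determine all linear congruences modulo $p$, valid for every large prime $p$, among finitely many sums
$$\sum_{k=0}^{p-1}u_kt^k\qquad\text{and}\qquad\sum_{k=0}^{p-1}ku_kt^k$$
at nondegenerate rational arguments $t$. They all come from isogenies. Moreover, a congruence with integer coefficients of size at most $B$ holds for all good primes once it holds for those below $C\log B$, and this order of magnitude is best possible. The same is true of linear relations among the entries of the Cartier operator on the de Rham cohomology of any abelian variety over a number field. These results follow from a quantitative analogue of W\"ustholz's analytic subgroup theorem, in which the logarithm of an algebraic point is replaced by the $p$-th powers of a single invariant derivation.
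\end{abstract}
\maketitle

\section{Introduction}

For $n\in\N=\{0,1,2,\ldots\}$ put
$$A_n(x)=\sum_{k=0}^n\binom nk^2\binom{n+k}k^2x^k,\qquad
\beta_n(x)=\sum_{k=0}^n\binom nk^2\binom{n+k}kx^k,$$
and $D_n(x)=\sum_{k=0}^n\binom nk\binom{n+k}kx^k$. At $x=1$ these are Ap\'ery's numbers for $\zeta(3)$ and $\zeta(2)$, and the central Delannoy numbers. Z.-W. Sun [Su] established congruences such as
\begin{equation}\label{sun}
\sum_{k=0}^{p-1}(-1)^kA_k(x)\equiv\sum_{k=0}^{p-1}\frac{\binom{2k}k^3}{16^k}x^k\pmod{p^2}
\end{equation}
for odd primes $p$. He also expressed sums like $\sum_{k<p}\binom{2k}k^2/(-16)^k$ through binary quadratic forms, and conjectured further congruences after testing them on a computer.

Two general questions lie behind such results. Which congruences of this kind exist? How many primes must be tested before a congruence is certain? We answer both for linear congruences modulo $p$ among sums that come from curves.

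Given $r,s\in\Q[w]$ of degree at most $2$, let
\begin{equation}\label{uk}
u_k=[w^k]\sum_{j=0}^k\binom kj^2r(w)^{k-j}s(w)^j\qquad(k\in\N),
\end{equation}
where $[w^k]$ extracts the coefficient of $w^k$. Here are some examples, with $g=(1+w)(1+x+xw)$.
$$\begin{array}{c|c|c}
u_k&r&s\\ \hline
\binom{2k}k^2&(1+w)^2&(1+w)^2\\[2pt]
\beta_k(x)&1+w&x(1+w)^2\\[2pt]
\sum_j\binom kj^3&1+w&w(1+w)\\[2pt]
\sum_j\binom kj^2\binom{2j}jx^j&w&x(1+w)^2\\[2pt]
D_k(x)D_k(x')&(x'+1)g&x'g
\end{array}$$
To such a sequence and a number $t\in\Q$ we attach a curve and two differentials:
$$y^2=f_t(w):=(w-t(r+s))^2-4t^2rs,\qquad
\omega=\frac{dw}y,\qquad \eta=-\frac t2\cdot\frac{\partial f_t}{\partial t}\cdot\frac{dw}{y^3}.$$
Call $(u,t)$ \emph{admissible} if $f_t$ is squarefree of degree $3$ or $4$ and the classes of $\omega,\eta$ form a basis of the de Rham cohomology of the curve. We identify this space with $\HdR(E)$, where $E$ is the Jacobian. Since $\eta=t\,\partial\omega/\partial t$, the basis condition holds whenever $t\,dj/dt\ne0$, where $j$ is the $j$-invariant. If $f_t$ is squarefree of degree $3$ or $4$ for some $t$, then $j$ has a pole at $t=0$, and so all but finitely many $t$ are admissible.

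Fix admissible pairs $(u^{(i)},t_i)$ for $1\le i\le m$, with associated $E_i,\omega_i,\eta_i$. We study the congruence
\begin{equation}\label{cong}
\sum_{i=1}^m\sum_{k=0}^{p-1}(a_ik+b_i)u_k^{(i)}t_i^k\equiv c\pmod p.
\end{equation}
In each $\Q$-isogeny class met by the $E_i$, choose a curve $E$ and an invariant form $\omega_E\ne0$. For each $E_i$ in the class choose an isogeny $\varphi_i:E\to E_i$ over $\Q$, and write $\varphi_i^*\omega_i=\mu_i\omega_E$. We say that \eqref{cong} is \emph{geometric} if $c=0$ and, for every class,
\begin{equation}\label{geom}
\xi_E:=\sum_{E_i\sim E}\mu_i^{-1}\varphi_i^*(a_i\eta_i+b_i\omega_i)=0\quad\text{in }\HdR(E).
\end{equation}
If the $E_i$ are pairwise non-isogenous over $\Q$, this just says that all $a_i$, $b_i$ and $c$ vanish.

\begin{theorem}\label{T1}
There are constants $p_0$ and $C$, depending only on the pairs $(u^{(i)},t_i)$, with the following property. Let $B\ge2$, and let $a_i,b_i,c$ be integers of absolute value at most $B$.

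{\rm(i)} If \eqref{cong} is geometric, then it holds for every prime $p>p_0$.

{\rm(ii)} Otherwise, for every $X\ge C\log B$, it fails for at least $X/(C\log X)$ primes $p\in(p_0,X]$.

In particular, if \eqref{cong} holds for $p_0<p\le C\log B$, then it holds for all $p>p_0$.
\end{theorem}

\begin{remark}
(i) The order $\log B$ cannot be lowered. Take pairwise non-isogenous $E_i$. The box principle gives a nonzero vector of coefficients with $\log B\le(1+o(1))X/(2m+1)$ for which \eqref{cong} holds whenever $p_0<p\le X$. We have not tried to compute $C$.

(ii) If all $a_i$ vanish, the sums are congruent to Frobenius traces, which are $O(\sqrt p)$. The congruence then becomes an equality for large $p$ and can be studied with Galois representations. The smallness of traces also underlies the transcendence results of Luca and Zudilin [LZ] and of Matsusaka and Seki [MS] for Frobenius traces modulo varying primes. Nothing of this kind is available for the sums weighted by $k$.

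(iii) The theorem gives only a necessary condition for a congruence modulo $p^2$. It also does not cover sums of $A_k(x)$ itself: by \eqref{sun} and Clausen's formula these lead to quadratic relations. See Section 4.
\end{remark}

\begin{corollary}
Let $m_1,\ldots,m_l\in\Z\setminus\{0,8,16\}$, and suppose that the sets of odd prime divisors of the numbers $m_i(m_i-16)$ are pairwise distinct. If the integers $a_i,b_i,c$ are not all zero, then
$$\sum_{i=1}^l\sum_{k=0}^{p-1}\frac{a_ik+b_i}{m_i^k}\binom{2k}k^2\not\equiv c\pmod p$$
for a set of primes of positive lower density.
\end{corollary}

\begin{proof}
For $t=1/m_i$ we have $f_t=-4tw(w^2+aw+1)$ with $a=2-m_i/4$. Hence $j=256(a^2-3)^3/(a^2-4)$, and $a=0$ is the only rational zero of $dj/da$. So the pairs are admissible. The odd primes at which $j$ is not integral are those dividing $m_i(m_i-16)$, and this set is an isogeny invariant. Now apply Theorem \ref{T1}.
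\end{proof}

Theorem \ref{T1} is a special case of a result on abelian varieties. From now on $K$ is a number field, and $\p$ is a prime of $K$ above $p$. Every $K$-vector space that occurs carries a fixed basis. A vector has \emph{size at most} $B$ if its coordinates lie in $\OO_K$ and all their conjugates have absolute value at most $B$. We always take $B\ge2$.

Let $A$ be an abelian variety over $K$, and let $\Omega^1(A)$ be its space of invariant forms. Put $\mathcal M=\Hom_K(\HdR(A),\Omega^1(A))$, and let $\mathcal M_0$ be the subspace of maps that commute with $\End_K(A)$. For large $\p$ of degree one, the Cartier operator $\Ca_\p$ of $A$ modulo $\p$ is an element of the reduction of $\mathcal M$.

\begin{theorem}\label{T2}
There are constants $p_0$ and $C$, depending only on $A/K$ and the bases, with the following property. Let $\Lambda$ be a linear form on $\mathcal M$ and let $\gamma\in K$, both of size at most $B$.

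{\rm(i)} If $\gamma=0$ and $\Lambda(\mathcal M_0)=0$, then $\Lambda(\Ca_\p)\equiv\gamma\pmod\p$ for all $\p$ of degree one with $p>p_0$.

{\rm(ii)} Otherwise, for every $X\ge C\log B$, at least $X/(C\log X)$ primes $p\in(p_0,X]$ lie below some $\p$ of degree one with $\Lambda(\Ca_\p)\not\equiv\gamma\pmod\p$.
\end{theorem}

Both theorems rest on the next one, which is our main result. Let $G$ be a connected commutative algebraic group over $K$, and regard $v\in\Lie G$ as an invariant derivation. Modulo a large prime $\p$, its $p$-th power $v^{[p]}$ is again an invariant derivation. So an invariant form $\omega$ yields a residue $\omega(v^{[p]})\in\OO_K/\p$. Let $G_v$ be the smallest algebraic subgroup whose Lie algebra contains $v$. It is connected and defined over $K$. We say that $\omega$ is \emph{exact on} $G_v$ if its restriction is $d\chi$ for a homomorphism $\chi:G_v\to\Ga$.

\begin{theorem}\label{T3}
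There are constants $p_0$ and $C$, depending only on $G/K$, $v$ and the bases, such that the following holds for every invariant form $\omega$ of size at most $B$.

{\rm(i)} If $\omega$ is exact on $G_v$, then $\omega(v^{[p]})\equiv0\pmod\p$ whenever $p>p_0$.

{\rm(ii)} Otherwise, for every $X\ge C\log B$, at least $X/(C\log X)$ primes $p\in(p_0,X]$ lie below some $\p$ with $\omega(v^{[p]})\not\equiv0\pmod\p$.
\end{theorem}

\begin{remark}
The closest earlier result known to us is due to Bost [Bo, Theorem 2.3], following D. V. and G. V. Chudnovsky [CC] and Andr\'e [An]. It says that a subalgebra $\mathfrak h\subset\Lie G$ which is closed under $p$-th powers for almost all $\p$ is algebraic. See Graftieaux [Gr] for related effective results and Tang [T] for versions with densities.

Bost's hypothesis concerns the $p$-th powers of \emph{all} vectors of $\mathfrak h$, whereas a congruence like \eqref{cong} gives information about one vector only. Theorem \ref{T3} contains the commutative case of his theorem. Indeed, if $v\in\mathfrak h$ and $\omega(\mathfrak h)=0$, then $\omega=d\chi$ on $G_v$, and $d\chi(v)=0$ forces $\chi=0$ by minimality. Thus $\Lie G_v\subset\mathfrak h$ for all $v\in\mathfrak h$.

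The step from Bost's theorem to Theorem \ref{T3} parallels the step from the Schneider--Lang criterion to W\"ustholz's theorem [W2]. In the same way, Theorem \ref{T2} corresponds to the description of linear relations among complex $1$-periods by Huber and W\"ustholz [HW].
\end{remark}

Our last result concerns an algebraic series $f=\sum_{n\ge0}a_nt^n\in\Q[[t]]$. The criteria in [CC], [An] and [DR] for the algebraicity of $\int f\,dt$ or $\exp\int f\,dt$ use the coefficients $a_{np-1}$ for all $n$. We need only $n=1$. Let $\Gamma$ be the smooth projective curve with function field $\Q(t,f)$, and let $P\in\Gamma(\Q)$ be the point defined by the expansion.

\begin{theorem}\label{T4}
Suppose that the primes $p$ with $a_{p-1}\not\equiv0\pmod p$ have lower density zero.

{\rm(i)} If $a_0=0$, then $f\,dt$ is the pull-back of an invariant form under a rational map from $\Gamma$ to a commutative algebraic group, which is regular at $P$ and has zero differential there. Conversely, such a representation gives $a_{p-1}\equiv0\pmod p$ for all large $p$.

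{\rm(ii)} If the Jacobian of $\Gamma$ is simple over $\Q$ and $f\,dt$ has no residues, then $\int f\,dt$ is algebraic.
\end{theorem}

Theorem \ref{T3} is proved in Section 2, and the other theorems are derived from it in Section 3. Section 4 contains two conjectures.

\section{Proof of Theorem 1.3}

We use Baker's method at the single point $0$, taking many more derivatives along $v$ than in the other directions. Unequal orders of derivation, and parameters adapted to the rank of the linear system, go back to Philippon and Waldschmidt [PW]. The extra factor $\Ga$ and the expansion in algebraic local parameters are devices of Hirata-Kohno and G. V. Chudnovsky; see Gaudron [Ga]. Lemma \ref{zero} adapts the multiplicity estimates of [P] and [W1]. The hypothesis on $v^{[p]}$ enters through Lemma \ref{arith}(c), which makes derivatives along $v$ cost very little in denominators.

We need two standard facts.

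(A) \emph{The Cartier operator} (see [K, Section 7.1]). On smooth varieties over a perfect field of characteristic $p$, the operator $\Ca$ acts on closed $1$-forms, kills exact forms and commutes with pull-back. In one variable,
$$\Ca\Big(\sum_n e_nt^{n-1}dt\Big)=\sum_ne_{np}^{1/p}\,t^{n-1}dt.$$
For a derivation $\partial$ one has $(\Ca\omega)(\partial)^p=\omega(\partial^p)-\partial^{p-1}(\omega(\partial))$. So on a commutative group $\Ca$ preserves invariant forms, and
\begin{equation}\label{cartier}
(\Ca\omega)(v)^p=\omega(v^{[p]}).
\end{equation}

(B) \emph{Growth of the exponential map} [S2]. A connected commutative algebraic group over $\C$ has a projective embedding in which $\exp$ is given by entire functions $\theta$, without common zeros, satisfying $\log|\theta(z)|\le c(1+|z|^2)$.

Part (i) of the theorem is immediate. Homomorphisms respect $p$-th powers, and $p$-th powers vanish in $\Lie\Ga$. The forms exact on $G_v$ make up a fixed subspace, and its integral points are finitely generated. So one $p_0$ serves for all of them.

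For part (ii) we restrict $\omega$ to $G_v$ and multiply it by a fixed integer. Thus \emph{we assume that $G=G_v$ and that $\omega$ is not exact}. In particular $d=\dim G\ge1$.

Embed $G$ in a projective space with the origin at $(1:0:\cdots:0)$. After a linear change, $d$ of the affine coordinates, say $x_1,\ldots,x_d$, are local parameters at $0$ with $dx_1(v)=1$ and $dx_i(v)=0$ for $i\ge2$. Their differentials at $0$ are coordinates $z_1,\ldots,z_d$ on $\Lie G$, in which $v=(1,0,\ldots,0)$.

For integers $1\le D\le L$, let $\mathcal E$ be the space of polynomials over $\overline K$ of degree $<L$ in each $x_i$ and of degree $<D$ in a further variable $y$. It is a space of functions on $G\times\Ga$ of dimension $n=L^dD$. For $F\in\mathcal E$ put
$$\widehat F(z)=F(x(\exp z),\omega(z)).$$
Let $\rho(N)$ be the rank of the map that sends $F$ to the terms of $\widehat F$ of degree $<N$. Clearly $\rho(N)\le N^d$. Given an integer $W\ge1$, the \emph{weight} of $\alpha\in\N^d$, and of a monomial with exponent $\alpha$, is
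$$\wt\alpha=\alpha_1+W(\alpha_2+\cdots+\alpha_d).$$

\begin{lemma}\label{zero}
There is a constant $c_1\ge1$, depending only on the embedded group $G$, with the following property. Let $U\ge c_1L$ be an integer. Suppose that $F\in\mathcal E$ is nonzero and that $\widehat F$ has no term of weight $<WU$. Then
$$U\le c_1DL,\qquad\text{and}\qquad\rho(N)\le\frac{c_1n}W\Big(\frac NU\Big)^d\quad\text{for all }N\ge U.$$
\end{lemma}

\begin{proof}
We work over $\overline K$. Constants $c,c_0$ depend only on the embedded group. Let $H\subset\Lie(G\times\Ga)$ be the kernel of $\omega-dy$. It projects isomorphically onto $\Lie G$. Let $\partial_1,\ldots,\partial_d$ be its basis above $\partial/\partial z_1,\ldots,\partial/\partial z_d$. The hypothesis says that $\partial^\alpha F(0)=0$ for $\wt\alpha<WU$.

\emph{Step 1: a subvariety.} Let $\OO$ be the local ring of $G\times\Ga$ at $0$. Put $h=\lfloor(U-1)/(d+1)\rfloor$, so that $h\ge U/(2d+2)$ if $c_1\ge2d+2$. For $0\le j\le d+1$ let $I_j\subset\OO$ be generated by the $\partial^\alpha F$ with $\wt\alpha\le jhW$. These $d+2$ ideals are increasing, nonzero and proper. Hence $\dim\OO/I_j=\dim\OO/I_{j+1}$ for some $j$, and then $I_j$ and $I_{j+1}$ have a common minimal prime $\q$. Let $V\ni0$ be the corresponding subvariety, and let $\nu=\dim V\le d$. By the Leibniz rule,
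\begin{equation}\label{leib}
\partial^\alpha(I_j\OO_\q)\subset\q\OO_\q\qquad\text{for }\wt\alpha\le hW.
\end{equation}
Write $\ell$ for the length of $\OO_\q/I_j\OO_\q$.

\emph{Step 2: an upper bound for $\ell$.} Near $(0,0)$ we have $x_i(g+g')=P_i(g,g')/Q(g,g')$, where $P_i,Q$ are polynomials in the affine coordinates and $Q(0,0)\ne0$. Apply $\partial^\alpha$ in the variables $(g',y')$ to
$$Q(g,g')^{dL}F(x(g+g'),y+y'),$$
and then set $(g',y')=0$. The result $F_\alpha$ is a polynomial of degree at most $c_0L$ in the affine coordinates of $g$ and at most $D$ in $y$. It equals $Q(g,0)^{dL}\partial^\alpha F$ plus an $\OO$-linear combination of the $\partial^\gamma F$ with $\gamma\le\alpha$ componentwise and $\gamma\ne\alpha$. So $I_j$ is generated by some of the $F_\alpha$.

Embed $\overline G\times\PP^1$ by the forms of bidegree $(c_0L,D)$, and let $\deg$ denote degrees in this embedding. The $F_\alpha$ become linear forms, and $\deg(\overline G\times\PP^1)\le cn$. In the regular local ring $\OO_\q$, a choice of $d+1-\nu$ general linear combinations of the generators is a system of parameters. Its colength is an intersection multiplicity, and it is at least $\ell$. B\'ezout's inequality [F, Theorem 12.3] therefore gives
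\begin{equation}\label{bez}
\ell\deg V\le cL^dD.
\end{equation}
Expanding the intersection number and using $D\le L$, we see that $\deg V\ge L^{\nu-1}D$ if $\nu\ge1$. Also $\deg V\ge L^\nu$ if $V\to G$ is generically finite onto its image.

\emph{Step 3: a lower bound for $\ell$.} Let $T$ be the tangent space of $V$ at its generic point. Choose $J\subset\{1,\ldots,d\}$ such that the $\partial_i$ with $i\in J$ form a basis of $(H+T)/T$ over the function field of $V$. If $\partial_1\notin T$, we take $1\in J$. Put $e=|J|$. There are $g_i\in\q\OO_\q$ $(i\in J)$ with $\partial_ig_{i'}\equiv\delta_{ii'}\pmod\q$ for $i,i'\in J$.

List the exponents of weight at most $hW$ supported on $J$ as $\alpha^{(1)},\alpha^{(2)},\ldots$, in order of nondecreasing total degree. By the Leibniz rule, the sets
$$\mathfrak a_k=\{g\in\OO_\q:\ \partial^{\alpha^{(i)}}g\in\q\OO_\q\text{ for all }i\le k\}$$
are ideals. They contain $I_j$ by \eqref{leib}. The monomial in the $g_i$ with exponent $\alpha^{(k)}$ lies in $\mathfrak a_{k-1}\setminus\mathfrak a_k$. So $\ell$ is at least the number of listed exponents, which gives
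\begin{equation}\label{low}
\ell\ge(h/d)^e,\qquad\text{and}\qquad\ell\ge W(h/d)^e\quad\text{if }1\in J.
\end{equation}

\emph{Step 4: the position of $V$.} Suppose that $T\not\subset H$. Then $\nu\ge1$ and $e=d+1-\nu$. Now \eqref{bez} and \eqref{low} give $(h/d)^e\le cL^e$, which is false if $c_1$ is large. Hence $T\subset H$. It follows that $e=d-\nu$ and $\deg V\ge L^\nu$.

Suppose next that $\partial_1\in T$. Then $\partial_1\q\subset\q$, so $V$ contains the Zariski closure $G'$ of the one-parameter subgroup tangent to $\partial_1$. The group $G'$ maps onto $G$, because $G=G_v$. Thus $V=G'$ and $\Lie G'=H$. The kernel of $G'\to G$ is a finite subgroup of $\Ga$, so it is trivial. Then $G'$ is the graph of a homomorphism $\chi$ with $d\chi=\omega$, contrary to our assumption. Hence $1\in J$, and
\begin{equation}\label{key}
W(h/d)^e\deg V\le cL^dD.
\end{equation}
Since $e\ge1$ and $\deg V\ge L^{d-e}$, this proves $U\le c_1DL$ for large $c_1$.

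\emph{Step 5: the rank.} Let $F'\in\mathcal E$ satisfy $\partial^\alpha F'\in\q$ for all $\alpha$ supported on $J$ with $|\alpha|<N$. Then the same holds for all $\alpha$ with $|\alpha|<N$, by induction on $|\alpha|$. Indeed, if $g\in\q$, then modulo $\q$ each $\partial_ig$ is a linear combination of the $\partial_{i'}g$ with $i'\in J$; so the indices outside $J$ can be replaced one at a time. As $0\in V$, the series $\widehat{F'}$ has no term of degree $<N$.

The conditions on $F'$ say that at most $N^e$ linear forms $F'_\alpha$ vanish on $V$. The restrictions to $V$ of all linear forms make up a space of dimension at most $\deg V+\nu$. Hence $\rho(N)\le(d+1)N^e\deg V$, and \eqref{key} completes the proof.
\end{proof}

Now fix $W$. We pass to coordinates whose first axis osculates the curve $\exp(z_1v)$. On this curve $x_i=g_i(x_1)$ for $i\ge2$, where $g_i\in x_1^2K[[x_1]]$. Let $g_i^*$ consist of the terms of $g_i$ of degree at most $W$, and set
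$$t_1=x_1,\qquad t_i=x_i-g_i^*(x_1)\quad(2\le i\le d).$$
Let $\lambda(t)=\sum_{\alpha\ne0}c_\alpha t^\alpha$ be the formal primitive of $\omega$. In these coordinates $\widehat F$ becomes $F(x(t),\lambda(t))$.

\begin{lemma}\label{arith}
There is an integer $M\ge1$, depending on $W$ but not on $\omega$, such that $Mg_i^*\in\OO_K[x_1]$ and the following hold.

{\rm(a)} For every $\alpha$, we have $t^\alpha=z^\alpha+(\text{terms of larger weight})$.

{\rm(b)} For $\alpha\ne0$, we have $M^{|\alpha|}\gcd(\alpha_1,\ldots,\alpha_d)\,c_\alpha\in\OO_K$.

{\rm(c)} If $p\nmid M$ and $\omega(v^{[p]})\equiv0\pmod\p$, then $c_\alpha$ is $\p$-integral whenever $\wt\alpha<Wp$.
\end{lemma}

\begin{proof}
(a) Each $t_i-z_i$ has only terms of degree at least $2$. For $i\ge2$ it has no term $z_1^k$ with $k\le W$, by construction.

(b) The coefficients of the basic invariant forms are algebraic power series in $t$. By Eisenstein's theorem, for a suitable $M$ the coefficient $\alpha_ic_\alpha$ of $\partial\lambda/\partial t_i$ lies in $M^{-|\alpha|}\OO_K$.

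(c) Enlarge $M$ so that it is divisible by $W!$ and by the discriminant of $K$. Enlarge it further so that $G$ has a smooth model over $\OO_K[1/M]$ on which $t_1,\ldots,t_d$ are formal coordinates and $dz_1,\ldots,dz_d$ form a basis of the invariant forms.

By (b), only the exponents $\alpha=(jp,0,\ldots,0)$ with $1\le j<W$ need attention. Let $\iota$ be the inclusion of the formal $t_1$-axis. By (a), $\iota^*dz_i$ is divisible by $t_1^W$ for $i\ge2$. By \eqref{cartier}, the invariant form $\Ca\omega$ modulo $\p$ kills $v$, so it is a linear combination of $dz_2,\ldots,dz_d$. Therefore
$$\iota^*\Ca\omega=\Ca\,\iota^*\omega=\sum_{j\ge1}\big(jp\,c_{(jp,0,\ldots,0)}\bmod\p\big)^{1/p}\,t_1^{j-1}dt_1$$
is divisible by $t_1^W$. Thus $jp\,c_{(jp,0,\ldots,0)}\equiv0\pmod\p$ for $j\le W$. As $p$ is unramified and $p\nmid j$, the claim follows.
\end{proof}

We shall also use the following consequence of the estimates of Chebyshev and Mertens:
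\begin{equation}\label{mert}
\sum_p\min\{D,\lfloor Y/p\rfloor\}\log p\le Y\log D+O(Y)\qquad(Y\ge D).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}{\rm(ii)}]
Let $\kappa=[K:\Q]$, and put
$$q=6d+1,\qquad q_1=(q+1)\kappa,\qquad W=\lceil c_1(2q)^dq_1\rceil.$$
This fixes $M$. Next, $D$ will be a large constant, and we take any $L\ge C_0\log B$, where $C_0$ is large in terms of $D$. \emph{The implied constants below, and the constants $c$, do not depend on $D$, $L$ or $\omega$.}

\emph{Step 1: the order of vanishing.} If $\rho(N)<n$, then Lemma \ref{zero}, applied with all weights equal to $1$, shows that $N\le c_1DL$. So there is a largest $N$ with $\rho(N)\le n/q_1$. Put $U=\lfloor N/q\rfloor$ and $Y=WU$. From $(N+1)^d\ge\rho(N+1)>L^dD/q_1$ we get, for large $D$,
\begin{equation}\label{U}
c_1L\le U\le c_1DL\qquad\text{and}\qquad\log\frac UL\ge\frac1d\log D-O(1).
\end{equation}
If $C_0$ is large, we also have
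\begin{equation}\label{small}
D\log(BU)\le U,\qquad D\sqrt Y\log Y\le U,\qquad\sqrt Y>\max\{M,p_0\}.
\end{equation}
Note that $N+1\le2qU\le Y$.

\emph{Step 2: the auxiliary function.} Take a monomial of $\mathcal E$, substitute $x(t)$ and $\lambda(t)$, and consider the coefficient of $t^\alpha$ with $|\alpha|<N$. By Cauchy's inequality on a fixed polydisc, its conjugates are at most $c^{N+L}(cB)^D=e^{O(U)}$. By Lemma \ref{arith}(b), its product with $M^{N+dL}$ is an $\OO_K$-linear combination of fractions $1/(k_1\cdots k_j)$ with $j<D$ and $k_1+\cdots+k_j\le N$.

In the common denominator of these fractions, each prime $p\le\sqrt N$ contributes a factor at most $N^D$. Each larger prime has exponent at most $\min\{D,\lfloor N/p\rfloor\}$. By \eqref{mert} and \eqref{small}, the logarithm of this denominator is at most $N\log D+O(U)$.

So the vanishing of all terms of $\widehat F$ of degree $<N$ amounts to at most $\kappa\rho(N)\le n/(q+1)$ linear equations over $\Z$ in $n$ unknowns, with coefficients at most $\exp(N\log D+O(U))$. Siegel's lemma gives a solution $F\ne0$ whose coefficients are integers of maximum absolute value $\|F\|$, where
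\begin{equation}\label{height}
\log\|F\|\le\frac Nq\log D+O(U)\le U\log D+O(U).
\end{equation}

The series $\widehat F$ has a term of weight $<WU$. Otherwise Lemma \ref{zero} would give $\rho(N+1)\le c_1(2q)^dn/W\le n/q_1$, against the choice of $N$. Let $\Phi z^\alpha$ be a nonzero term of least weight. Then $\alpha_2+\cdots+\alpha_d<U$ and $|\alpha|\ge N\ge qU$, so
\begin{equation}\label{alpha}
\alpha_1\ge6dU.
\end{equation}
By Lemma \ref{arith}(a), $\Phi\in K^\times$ is also the coefficient of $t^\alpha$ in $F(x(t),\lambda(t))$.

\emph{Step 3: $\Phi$ is small.} Fix an embedding $\sigma:K\to\C$. By (B), we can write $x_i(\exp z)=\theta_i(z)/\theta_0(z)$ with entire functions satisfying $\theta_0(0)=1$ and $\log|\theta_i(z)|\le c(1+|z|^2)$. The function $\theta_0^{dL}\widehat F$ is entire. Its coefficient at $z^\alpha$ is $\sigma\Phi$, because $\alpha$ has least weight. Cauchy's inequality on the polydisc with radii $(R,1,\ldots,1)$, where $R=\sqrt{U/L}$, gives
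$$|\sigma\Phi|\le n\|F\|\,e^{cLR^2}(cBR)^DR^{-\alpha_1}.$$
By \eqref{U} and \eqref{alpha} we have $\alpha_1\log R\ge3U\log D-O(U)$. Together with \eqref{small} and \eqref{height}, this yields
\begin{equation}\label{upper}
\frac1\kappa\log|\mathrm N_{K/\Q}\Phi|\le-2U\log D+O(U).
\end{equation}

\emph{Step 4: the denominator of $\Phi$.} The number $M^{dL}\Phi$ is an $\OO_K$-linear combination of products of fewer than $D$ coefficients $c_\gamma$. In each product the weights of the $\gamma$ add up to less than $Y$. As in Step 2, the primes $p\le\sqrt Y$ contribute $e^{O(U)}$ to the denominator. They include the divisors of $M$.

Let $p>\sqrt Y$. By Lemma \ref{arith}(b), each factor $c_\gamma$ has $\p$-adic order at least $-1$, and it is $\p$-integral if $p>Y$. So $\p$ has exponent at most $D$ in the denominator. Suppose moreover that $\omega(v^{[p]})\equiv0\pmod\p$. Then every non-integral factor has weight at least $Wp$, by Lemma \ref{arith}(c). In this case the exponent is at most $\min\{D,\lfloor U/p\rfloor\}$.

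Let $\psi$ be the sum of $\log\mathrm N\p$ over the $\p$ with $\sqrt Y<p\le Y$ and $\omega(v^{[p]})\not\equiv0\pmod\p$. By \eqref{mert},
\begin{equation}\label{lower}
\frac1\kappa\log|\mathrm N_{K/\Q}\Phi|\ge-U\log D-O(U)-\frac{D\psi}\kappa.
\end{equation}

\emph{Step 5: conclusion.} Comparing \eqref{upper} with \eqref{lower}, we find
$$D\psi/\kappa\ge U(\log D-O(1)).$$
Fix $D$ so large that the right-hand side is at least $U$. Then $\psi\ge\kappa L/D$.

Given $X\ge C\log B$ with $C$ large, take $L=\lfloor X/(c_1WD)\rfloor$. Then $Y\le X$ by \eqref{U}. Each rational prime contributes at most $\kappa\log X$ to $\psi$. So at least $L/(D\log X)\ge X/(C\log X)$ primes in $(p_0,X]$ contribute. This proves the theorem.
\end{proof}

\section{Proofs of Theorems 1.1, 1.2 and 1.4}

Let $\pi:A^\natural\to A$ be the universal vector extension of an abelian variety $A$ over $K$. For $\xi\in\HdR(A)$, the class $\pi^*\xi$ is represented by a unique invariant form $\omega_\xi$ on $A^\natural$ (see [MM]).

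\begin{lemma}\label{univ}
{\rm(i)} Let $\tilde v\in\Lie A^\natural$ lift $v\in\Lie A$. For all large $\p$ of degree one and all $\xi$ with integral coordinates,
$$\omega_\xi(\tilde v^{[p]})\equiv\langle\Ca_\p\xi,v\rangle\pmod\p.$$

{\rm(ii)} Let $G'\to A^\natural$ be a homomorphism from a connected algebraic group, under which $\omega_\xi$ pulls back to an exact form. Then $\xi$ restricts to zero on the image $A'$ of $G'$ in $A$.
\end{lemma}

\begin{proof}
(i) For $\xi$ in a basis, the equality of the classes of $\pi^*\xi$ and $\omega_\xi$ persists modulo all large $\p$. Hence $\pi^*\Ca_\p\xi=\Ca\omega_\xi$. Now use \eqref{cartier} over the residue field $\mathbb F_p$.

(ii) The kernel of $G'\to A'$ has finitely many components. So the image of $\pi_1(G'(\C))$ has finite index in $\pi_1(A'(\C))$, and $\HdR(A')\to\HdR(G')$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
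(i) The subspace $\mathcal M_0$ is defined by finitely many linear equations. For large $\p$ their reductions define the reduction of $\mathcal M_0$. The operator $\Ca_\p$ satisfies them by functoriality.

(ii) Let $v_1,\ldots,v_g$ be a basis of $\Lie A$, with lifts $\tilde v_j$. Write $\Lambda(\phi)=\sum_j\langle\phi\xi_j,v_j\rangle$ with $\xi_j\in\HdR(A)$. On $G_0=(A^\natural)^g\times\Gm$ put
$$v_0=\Big(\tilde v_1,\ldots,\tilde v_g,\,z\frac d{dz}\Big),\qquad
\omega_0=\sum_{j=1}^g\mathrm{pr}_j^*\omega_{\xi_j}-\gamma\frac{dz}z.$$
The derivation $z\,d/dz$ is its own $p$-th power. So Lemma \ref{univ}(i) gives $\omega_0(v_0^{[p]})\equiv\Lambda(\Ca_\p)-\gamma$ for large $\p$ of degree one.

To remove the primes of higher degree, write $K=\Q(\tau)$, where $\tau\in\OO_K$ has minimal polynomial $P$ of degree $\kappa$. Define $e_i\in K$ by
$$\sum_{i=0}^{\kappa-1}e_iT^i=\frac{P(T)}{(T-\tau)P'(\tau)}.$$
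Then $\sum_ie_i\tau^i=1$. For large $\p$, the residue of $\tau^p$ is a root of $P$, and it equals that of $\tau$ exactly when $\p$ has degree one. Hence $\sum_ie_i\tau^{ip}$ is $1$ modulo such $\p$, and $0$ modulo the others. On $G=G_0^\kappa$ put
$$v=(\tau^iv_0)_{0\le i<\kappa},\qquad\omega=\sum_ie_i\,\mathrm{pr}_i^*\omega_0.$$
Then $\omega(v^{[p]})\equiv\Lambda(\Ca_\p)-\gamma$ if $\p$ has degree one, and $\omega(v^{[p]})\equiv0$ otherwise.

The pair $(G,v)$ does not depend on $(\Lambda,\gamma)$, and a fixed multiple of $\omega$ has size $O(B)$. By Theorem \ref{T3}, it remains to show that if $\omega$ is exact on $G_v$, then $\gamma=0$ and $\Lambda(\mathcal M_0)=0$.

The $\tau^i$ are linearly independent over $\Q$, so $G_v$ maps onto $\Gm^\kappa$. The quotient of $G_v$ by its maximal torus is a vector extension of an abelian variety, and has no nontrivial homomorphism to a torus. Thus the maximal torus of $G_v$ maps onto $\Gm^\kappa$. As $A^\natural$ contains no nontrivial torus, we get $G_v\supset\{0\}\times\Gm^\kappa$. A homomorphism to $\Ga$ is trivial on this subgroup. Hence $\gamma e_i=0$ for all $i$, and so $\gamma=0$.

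Let $A'$ be the image of $G_v$ in $A^{g\kappa}$. Its Lie algebra contains $v'=(\tau^iv_j)_{i,j}$. By Lemma \ref{univ}(ii), the class $\xi'=(e_i\xi_j)_{i,j}$ vanishes on $A'$. Poincar\'e's reducibility theorem gives an idempotent $\varepsilon\in\End_K(A^{g\kappa})\otimes\Q$ with image $A'$. Then $\varepsilon_*v'=v'$ and $\varepsilon^*\xi'=0$. For $\phi\in\mathcal M_0$, the diagonal map $\phi'=\phi^{\oplus g\kappa}$ commutes with $\varepsilon^*$. Therefore
$$\Lambda(\phi)=\langle\phi'\xi',v'\rangle=\langle\varepsilon^*\phi'\xi',v'\rangle=\langle\phi'\varepsilon^*\xi',v'\rangle=0,$$
as required.
\end{proof}

\begin{lemma}\label{sums}
Let $(u,t)$ be admissible. For all large $p$ we have, modulo $p$,
$$\Ca\omega=\Big(\sum_{k=0}^{p-1}u_kt^k\Big)\omega\qquad\text{and}\qquad
\Ca\eta=\Big(\sum_{k=0}^{p-1}ku_kt^k\Big)\omega.$$
\end{lemma}

\begin{proof}
Put $Q(T)=(1-(r+s)T)^2-4rsT^2$. The generating function of the Legendre polynomials gives
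$$\sum_{k\ge0}T^k\sum_{j=0}^k\binom kj^2r^{k-j}s^j=Q(T)^{-1/2}\equiv Q(T)^{(p-1)/2}\pmod{p,\,T^p}.$$
The last polynomial has degree less than $p$ in $T$. Set $T=t/w$ in the terms of degree less than $p$, and take constant terms in $w$. As polynomials in $t$, we obtain
\begin{equation}\label{hasse}
\sum_{k=0}^{p-1}u_kt^k\equiv[w^{p-1}]f_t^{(p-1)/2}\pmod p.
\end{equation}
If $h\in\mathbb F_p[w]$ has degree at most $4$, then $hf_t^{(p-3)/2}$ has degree at most $2p-2$. Hence
$$\Ca\Big(\frac{h\,dw}{y^3}\Big)=\frac1y\,\Ca\big(hf_t^{(p-3)/2}dw\big)=\big([w^{p-1}]hf_t^{(p-3)/2}\big)\,\omega.$$
Take $h=f_t$ and $h=-(t/2)\,\partial f_t/\partial t$, and compare with \eqref{hasse} and its image under $t\,d/dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For each chosen curve $E$, let $v_E\in\Lie E$ be dual to $\omega_E$. The Cartier operator commutes with the $\varphi_i^*$. So by Lemma \ref{sums}, for all $p$ beyond a bound independent of the coefficients, the left-hand side of \eqref{cong} is congruent to
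$$\sum_E\langle\Ca_p\xi_E,v_E\rangle,$$
with $\xi_E$ defined in \eqref{geom}. This proves (i).

Let $A$ be the product of the chosen curves. They are pairwise non-isogenous over $\Q$, and $\End_\Q(E)=\Z$ for every elliptic curve over $\Q$. Hence $\mathcal M_0=\bigoplus_E\Hom(\HdR(E),\Omega^1(E))$. The form $\Lambda(\phi)=\sum_E\langle\phi\xi_E,v_E\rangle$ vanishes on this space only if every $\xi_E$ is zero. A fixed multiple of $(\Lambda,c)$ has size $O(B)$. So (ii) follows from Theorem \ref{T2} with $K=\Q$.
\end{proof}

\begin{remark}
Suppose that the $E_i$ have no complex multiplication and are pairwise non-isogenous over $\overline\Q$. Then the same proof works over any Galois number field $K$. So a nontrivial congruence \eqref{cong} cannot be rescued by restricting $p$ to the primes that split completely in $K$, for instance to $p\equiv1\pmod 4$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T4}]
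The function $t$ is a local parameter at $P$. Modulo a large prime $p$, the value of $\Ca(f\,dt)$ on the tangent vector $\partial/\partial t$ at $P$ is $a_{p-1}$.

(i) Suppose that $f\,dt=\varphi^*\omega$, where $\varphi$ is a rational map to a commutative group, regular at $P$, and $\omega$ is invariant. After a translation we have $\varphi(P)=0$. Let $v$ be the image of $\partial/\partial t$. By (A),
$$a_{p-1}\equiv\omega(v^{[p]})\pmod p$$
for large $p$. The case $v=0$ gives the converse statement.

Such a representation always exists over $\Q$, with a generalized Jacobian $J$ of $\Gamma$ as the group [S1, Chapter V]. By Theorem \ref{T3} and our hypothesis, $\omega=d\chi$ on $J_v$. Let $G$ be the quotient of $J\times\Ga$ by the graph of $\chi$. The form $\omega-dy$ descends to $G$, and its pull-back under the map induced by $(\varphi,0)$ is $f\,dt$. Since $d\chi(v)=\omega(v)=a_0=0$, the vector $(v,0)$ is tangent to the graph. So this map has zero differential at $P$.

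(ii) Let $A$ be the Jacobian. The form $f\,dt$ defines a class $\xi\in\HdR(\Gamma)=\HdR(A)$, and $\partial/\partial t$ defines a nonzero vector $v\in\Lie A$. By Lemma \ref{univ}(i), $a_{p-1}\equiv\omega_\xi(\tilde v^{[p]})$ for large $p$. By Theorem \ref{T3}, $\omega_\xi$ is exact on $(A^\natural)_{\tilde v}$. This group maps onto $A$, as $A$ is simple. Hence $\xi=0$ by Lemma \ref{univ}(ii), which means that $f\,dt$ is the differential of a rational function on $\Gamma$.
\end{proof}

\section{Two related conjectures}

The linearity of the congruence is essential in Lemma \ref{arith}(c), and our method does not reach relations of higher degree. The first conjecture is in the spirit of Rosen's philosophy of finite periods [R].

\begin{conjecture}
Suppose that $E_1,\ldots,E_m$ in Theorem \ref{T1} have no complex multiplication and are pairwise non-isogenous over $\overline\Q$. Then every nonzero integer polynomial in the $2m$ sums
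$$\sum_{k=0}^{p-1}u_k^{(i)}t_i^k,\qquad\sum_{k=0}^{p-1}ku_k^{(i)}t_i^k\qquad(1\le i\le m)$$
is nonzero modulo $p$ for a set of primes of density one.
\end{conjecture}

We also expect the finite test in Theorem \ref{T1} to remain valid for the polynomials $A_k(x)$.

\begin{conjecture}
Let $x_i,t_i\in\Q$ and $e_i\in\N$ for $1\le i\le m$. There are constants $p_0$ and $C$ with the following property. If $a_1,\ldots,a_m,c$ are integers of absolute value at most $B$, and
$$\sum_{i=1}^ma_i\sum_{k=0}^{p-1}k^{e_i}A_k(x_i)t_i^k\equiv c\pmod p$$
for all primes $p_0<p\le C\log B$, then this congruence holds for all primes $p>p_0$.
\end{conjecture}

\end{document}
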